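\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathfrak M}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[First moment with multiplicative weights]{The first moment of quadratic twists of modular $L$-functions with multiplicative weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the first moment of the central values $L(\frac12,f\otimes\chi_d)$ weighted by an arbitrary multiplicative function of $d$ of modulus at most $1$. In particular, the central values are orthogonal to the M\"obius function, and their first moment over smooth discriminants obeys Dickman's law. A companion result for the derivative gives, for every elliptic curve over $\mathbb Q$, the average of the regulator times the analytic order of the Tate--Shafarevich group over the twists of analytic rank one.
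\end{abstract}

\maketitle

\section{Introduction}

The first moment of quadratic twists of a modular $L$-function has been known since the work of Bump--Friedberg--Hoffstein \cite{BFH}, Murty--Murty \cite{MM} and Iwaniec \cite{Iw}. For forms of level one, Shen \cite{Sh} reduced the error term to $O(X^{1/2+\varepsilon})$. Arithmetic questions often attach to each twist a weight that depends on the factorization of the discriminant $d$. For example, the Birch--Swinnerton-Dyer formula divides by the product of the Tamagawa numbers, which is essentially multiplicative in $d$.

Formulas for the first moment over multiples of a small integer, such as that of Radziwi\l\l--Soundararajan \cite[Proposition 2]{RS}, control the small prime factors of $d$. They do not determine the distribution of the large prime factors, and they say nothing about $\mu(d)$. The obstacle is the range $n\asymp d\asymp X$ of the approximate functional equation. There Li's second moment estimate \cite{Li} and the sharp quadratic large sieve of Jiang--Lau--Tang \cite{JLT} give $O(X)$, which is the size of the main term. Munshi \cite{Mu} and Huang--Wei \cite{HW} met the same obstacle for a weight counting representations as a sum of two squares. They treated derivatives, whose main terms are larger. In this paper we find cancellation in this range for all multiplicative weights of modulus at most $1$.

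We first fix notation. Let $f$ be a newform of even weight $\kappa$, level $N_f$ and trivial character, with Hecke eigenvalues normalized so that $|\lambda(n)|\le\tau(n)$. Put $Q=8N_f$, and let $\D$ be the set of positive square-free integers in a fixed reduced class modulo $Q$. Let $\chi_d=\leg{\cdot}{d}$ be the Jacobi symbol. The root number of $L(s,f\otimes\chi_d)$ is constant on $\D$, and we write it as $(-1)^r$ with $r\in\{0,1\}$. Define
\begin{gather*}
Z(s):=\sum_{c\ge1}\frac{\lambda(c^2)}{c^{1+2s}}=\prod_pZ_p(s),\qquad
\eta_s(d):=\prod_{p\mid d}Z_p(s)^{-1},\\
\lambda_s(n):=\lambda(n)\prod_{p\mid n,\ p\nmid N_f}(1+p^{-1-2s})^{-1}.
\end{gather*}
Apart from the factors at $N_f$, $Z(s)$ is $L(1+2s,\operatorname{sym}^2f)/\zeta(2+4s)$. It is holomorphic for $\Re s>-\frac14$, and $Z(0)>0$. A star restricts a sum to square-free integers, and $\Phi$ is a fixed smooth function with compact support in $(0,\infty)$.

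\begin{thm}\label{main}
Let $r=0$. There is $\delta>0$ such that, uniformly for multiplicative $h$ with $|h|\le1$ and for $1\le U\le\log X$,
\begin{align*}
\sum_{d\in\D}h(d)L(\tfrac12,f\otimes\chi_d)\Phi(\tfrac dX)
&=2Z(0)\sums_{n\le U}\frac{\lambda_0(n)}{\sqrt n}\sum_{d\in\D}h(d)\eta_0(d)\leg nd\Phi(\tfrac dX)\\
&\quad+O\left(XU^{-1/3}+X(\log X)^{-\delta}\right).
\end{align*}
\end{thm}

The inner sums on the right are ordinary mean values of multiplicative functions. Thus the classical theory of such mean values carries over to central values.

\begin{cor}\label{cor}
Let $r=0$.
\begin{enumerate}
\item[(i)] Let $h$ be multiplicative with $|h|\le1$, and suppose that $\sum_p(1-\Re h(p)\chi(p)p^{it})/p=\infty$ for every Dirichlet character $\chi$ and every real $t$. Then
\[
\sum_{d\in\D,\ d\le X}h(d)L(\tfrac12,f\otimes\chi_d)=o(X).
\]
\item[(ii)] For some $\delta>0$,
\[
\sum_{d\in\D}\mu(d)L(\tfrac12,f\otimes\chi_d)\Phi(\tfrac dX)\ll X(\log X)^{-\delta}.
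\]
\item[(iii)] For fixed $u\ge1$, with $\rho$ denoting Dickman's function,
\[
\sum_{\substack{d\in\D,\ d\le X\\ p\mid d\Rightarrow p\le X^{1/u}}}L(\tfrac12,f\otimes\chi_d)\sim\rho(u)\sum_{d\in\D,\ d\le X}L(\tfrac12,f\otimes\chi_d).
\]
\end{enumerate}
\end{cor}

\begin{proof}
Since $\eta_0(p)=1+O(1/p)$, an absolutely convergent convolution removes $\eta_0$ from the inner sums in Theorem \ref{main}. For (ii), take $U=\log X$ and use the Siegel--Walfisz theorem for $\mu$. For (i) and (iii), fix $U$ and use, respectively, Hal\'asz's theorem and the equidistribution of smooth numbers to a fixed modulus. Then let $U\to\infty$. The smoothing can be removed because the central values are non-negative.
\end{proof}

Now let $E/\mathbb Q$ be an elliptic curve of conductor $N_E$. Let $\mathcal E_1$ be the set of fundamental discriminants $\Delta$, coprime to $2N_E$, for which the twist $E_\Delta$ has analytic rank one. Let $S(E_\Delta)$ be the analytic order of the Tate--Shafarevich group, that is, the order predicted by the Birch--Swinnerton-Dyer formula.

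\begin{thm}\label{reg}
For every elliptic curve $E/\mathbb Q$ there is $C_E>0$ such that
\[
\sum_{\Delta\in\mathcal E_1,\ |\Delta|\le X}S(E_\Delta)\operatorname{Reg}(E_\Delta)\sim C_EX^{3/2}(\log X)^{a(E)},
\]
where $a(E)=\frac14,\frac38,\frac34,\frac58$ according as $[\mathbb Q(E[2]):\mathbb Q]=1,2,3,6$.
\end{thm}

These exponents are the values at $k=1$ of those in the heuristics of Delaunay--Roblot \cite{DR}; see also Delaunay \cite{De}. Theorem \ref{reg} is easier than Theorem \ref{main}, because the derivative supplies an extra logarithm. The saving in Theorem \ref{main} is small. It is not enough for the first moment over primes, or for the rank zero analogue of Theorem \ref{reg} for a general curve.

The idea of the proof is as follows. Positivity and a sieve let us discard the $d$ with an unusual factorization. On the remaining $d$ we write $h$ as a sum of convolutions, and apply the Cauchy--Schwarz inequality in $n$. Distributing the small primes evenly between the two factors keeps the resulting loss down to $(\log X)^{(1-\log2)/2}$. In return, both character sums are now shorter than the sum over $n$, and we show that their mean squares can be sieved in $n$ (Lemma \ref{key}). The mass of $\lambda(n)^2$ lies on a set of density about $(\log X)^{-1/2}$ or less, so sieving gains about $(\log X)^{1/4}$. The argument succeeds because
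\[
\tfrac12(1-\log2)=0.153\ldots<\tfrac14 .
\]

Bilinear decompositions of a general multiplicative function go back to Daboussi and Montgomery--Vaughan \cite{MV}. The small typical size of $\lambda(n)$ was exploited by Elliott--Moreno--Shahidi \cite{EMS} and Holowinsky \cite{Ho}. Radziwi\l\l--Yang \cite{RY} used factorization to win a logarithm in another borderline first moment. The cancellation of main terms in Lemma \ref{key} is modelled on Heath-Brown \cite{HB}. We rely throughout on the large sieve from the recent preprint \cite{JLT}.

\section{Preliminary lemmas}

We write $n\sim N$ for $N\le n<2N$, and $n^\flat$ for the square-free integer such that $n/n^\flat$ is a square. The small constant $\delta>0$ may change from line to line. Put $\LL=\log\log X$, $\vartheta=10^{-3}$ and
\begin{gather*}
K=\lfloor100\LL\rfloor,\qquad Y=(\log X)^{200},\qquad w=\exp(\LL^2),\\
y=\exp\big((\log X)^{1-2\vartheta}\big),\qquad R=\exp\big((\log X)^{1-\vartheta}\big),\qquad z=X^{1/\LL^2}.
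\end{gather*}
When $r=1$ we assume that $f$ comes from an elliptic curve. Then
\[
L_d:=L^{(r)}(\tfrac12,f\otimes\chi_d)\ge0\qquad(d\in\D),
\]
by Waldspurger and Guo \cite{Gu} for $r=0$ and by Gross--Zagier \cite{GZ} for $r=1$.

Set
\[
\gamma(s):=\Big(\frac{\sqrt{N_f}}{2\pi}\Big)^s\frac{\Gamma(\frac\kappa2+s)}{\Gamma(\frac\kappa2)},\qquad
V(x):=\frac1{2\pi i}\int_{(1)}\gamma(s)x^{-s}\frac{ds}{s^{r+1}}.
\]
Then $x^jV^{(j)}(x)\ll_{j,C}(1+x)^{-C}\log^r(2+1/x)$. For square-free $n$ and any $d$ coprime to $Q$, define
\begin{align*}
T_n(d)&:=\frac2{\sqrt n}\leg nd\sum_{(c,d)=1}\frac{\lambda(nc^2)}cV\Big(\frac{nc^2}d\Big),\\
M_n(d)&:=\frac2{\sqrt n}\leg nd\operatorname*{Res}_{s=0}\frac{\gamma(s)Z(s)\eta_s(d)\lambda_s(n)(d/n)^s}{s^{r+1}}.
\end{align*}

\begin{lem}\label{afe}
For $d\in\D$ we have $L_d=\sum^*_nT_n(d)$. For $d\asymp X$ and $n\le Y$ we have $T_n(d)=M_n(d)+O(X^{-1/10})$. Also $|\lambda(nc^2)|\le\tau(c^2)|\lambda(n)|$ for square-free $n$.
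\end{lem}

\begin{proof}
The first assertion is the usual approximate functional equation. For $(n,d)=1$ the Hecke relations give
\[
\sum_{(c,d)=1}\lambda(nc^2)c^{-1-2s}=Z(s)\eta_s(d)\lambda_s(n).
\]
Moving the contour in $V$ to $\Re s=-\frac18$ gives the second assertion. For the third, write $\lambda(p)=2\cos\theta$ at a good prime. Then $\lambda(p^{2e+1})=\lambda(p)\sin((2e+2)\theta)/\sin2\theta$, which is at most $(e+1)|\lambda(p)|$ in modulus. At bad primes $\lambda$ is completely multiplicative.
\end{proof}

We always write the residue in $M_n(d)$ as an integral over $|s|=1/\log X$. On that circle $\eta_s(d)\ll\LL^{O(1)}$ for $d\ll X$, and $|\lambda_s(n)|\le\tau(n)$ for $n\le Y$.

\begin{lem}[Jiang--Lau--Tang {\cite[Theorem 1.1]{JLT}}]\label{ls}
For $A,N\ge1$ and any complex numbers $\alpha(a)$,
\[
\sums_{n\sim N}\Big|\sums_{a\sim A,\ 2\nmid a}\alpha(a)\leg na\Big|^2\le25(N+A)\sums_{a\sim A,\ 2\nmid a}|\alpha(a)|^2.
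\]
\end{lem}

We shall also use the standard bound
\begin{equation}\label{mean}
\sums_{n\le x}g(n)\ll x\exp\Big(\sum_{p\le x}\frac{g(p)-1}p\Big),
\end{equation}
valid for non-negative multiplicative $g$ that are bounded on primes.

\begin{lem}\label{st}
For $X/Y<N\le X\log X$,
\[
\sums_{n\sim N,\ |\lambda(n)|\le(\log X)^{1/5}}\lambda(n)^2\ll N(\log X)^{-\delta}.
\]
\end{lem}

\begin{proof}
The $\lambda(p)$ have a limiting distribution, by \cite{BGHT} in the non-CM case and by Hecke in the CM case. Let $m(t)$ be the mean of $|\lambda(p)|^t$, so that $m(2)=1$. In the non-CM case
\[
m'(2)=\frac1\pi\int_0^\pi(1-\cos4\theta)\log|2\cos\theta|\,d\theta=\frac14,
\]
and in the CM case $m'(2)=\frac12$. In the sum we have $\lambda(n)^2\le(\log X)^{\sigma/5}|\lambda(n)|^{2-\sigma}$ for $0<\sigma<1$. By \eqref{mean}, the sum is $\ll N(\log X)^{\sigma/5+m(2-\sigma)-1+o(1)}$. The exponent is negative for small $\sigma$.
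\end{proof}

\begin{lem}\label{nu}
Let $\mathcal P$ be a set of primes up to $z$, and let $0\le g(p)\le4$ for $p\in\mathcal P$. There is a non-negative function $\nu_g(n)=\sum_{\ell\mid n}\xi_\ell$ that equals $\prod_{p\mid n,\,p\in\mathcal P}g(p)$ whenever at most $K$ primes of $\mathcal P$ divide $n$. The $\xi_\ell$ are supported on products of at most $2K$ distinct primes of $\mathcal P$, satisfy $|\xi_\ell|\le3^{\omega(\ell)}$, and
\[
\sum_\ell\frac{\xi_\ell}\ell=\prod_{p\in\mathcal P}\Big(1+\frac{g(p)-1}p\Big)+O\big((\log X)^{-60}\big).
\]
\end{lem}

\begin{proof}
Take the square of $\sum_{\ell\mid n}\prod_{p\mid\ell}(\sqrt{g(p)}-1)$, with $\ell$ running over products of at most $K$ distinct primes of $\mathcal P$. Then $\xi_\ell=\prod_{p\mid\ell}(g(p)-1)$ if $\omega(\ell)\le K$. The error is therefore $\ll2^{-K}\prod_{p\le z}(1+6/p)$.
\end{proof}

For $r=0$, versions of the next lemma appear in \cite{RS,Sh}. We give a proof along the lines of \cite{Iw} that covers both values of $r$.

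\begin{lem}\label{typeI}
There is $\delta>0$ such that, for $v\le X^\delta$,
\[
\sum_{d\in\D,\ v\mid d}\Big(L_d-\sums_{n\mid Q}M_n(d)\Big)\Phi(\tfrac dX)\ll X^{1-\delta}.
\]
\end{lem}

\begin{proof}
Let $\sigma>0$ be small and $v\le X^{\sigma/4}$. By Lemma \ref{afe} we may replace the bracket by $\sum^*_{n\nmid Q}T_n(d)$. Detect square-free $d$ by $\sum_{e^2\mid d}\mu(e)$. For any $d\asymp X$ coprime to $Q$,
\[
\sums_nT_n(d)\ll X^\varepsilon\int_{(\varepsilon)}|\gamma(s)L(\tfrac12+s,f\otimes\chi_{d^\flat})|\,|ds|.
\]
The large sieve and the approximate functional equation bound the sum of these $L$-values over $d^\flat\le x$ by $x^{1+\varepsilon}(1+|s|)^{O(1)}$, as in \cite[Corollary 2.5]{SY}. Also $T_n(d)\ll X^\varepsilon$ for $n\mid Q$. So the terms $e>X^{\sigma/4}$ contribute $O(X^{1-\sigma/4+\varepsilon})$.

Let $e\le X^{\sigma/4}$. Since $n\nmid Q$, the character $\psi(\cdot)\leg n\cdot$ is non-principal for every $\psi$ modulo $Q$. For fixed $n$ and $c$, the P\'olya--Vinogradov inequality bounds the sum over $d$ by $X^\varepsilon\sqrt n$. So the terms $n\le X^{1-\sigma}$ contribute $O(X^{1-3\sigma/4+\varepsilon})$.

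If $n>X^{1-\sigma}$, we may assume that $c\le X^\sigma$ and $n\le X^{1+\sigma}$. The conditions on $d$ have period $m=Q[v,e^2]c\ll X^{2\sigma}$. Write $n=n_1n_2$ with $n_1\mid m$ and $(n_2,m)=1$, so that $n_2>1$. By reciprocity and Poisson summation modulo $mn_2$, the sum over $d$ is
\[
\frac X{\sqrt{n_2}}\sum_{k\ne0}\leg k{n_2}b(k,n_2)\int\Phi(t)V\Big(\frac{nc^2}{Xt}\Big)e^{-2\pi ikXt/(mn_2)}\,dt,
\]
where $|b(k,n_2)|\le1$ and $b(k,\cdot)$ has period $m$. Only $|k|\le X^{4\sigma}$ matter. Expand $\leg k{n_2}b(k,n_2)$ in characters $\psi$ modulo $|k|m$. The series $\sum^*\lambda(n)\psi(n)n^{-s}$ is holomorphic for $\Re s\ge\frac34$, and is bounded there by $(|k|m|s|)^{O(1)}$. Summing over $n_2$ therefore gives a total of $O(X^{3/4+O(\sigma)})$.
\end{proof}

\section{Setup of the problem}

Let $H$ be multiplicative with $\frac14\le H(p)\le1$, and take $H=1$ when $r=0$. Let $h$ be multiplicative with $|h|\le H$. We may assume that $h$ is supported on square-free integers coprime to $Q$. Put
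\[
M(d):=\sums_{n\le Y}M_n(d),\qquad\MM:=X(\log X)^r\prod_{p\le X}\Big(1+\frac{H(p)-1}p\Big).
\]
Both of our theorems will follow from the next one.

\begin{thm}\label{tech}
Uniformly in $h$ and $H$,
\[
\sum_{d\in\D}h(d)\big(L_d-M(d)\big)\Phi(\tfrac dX)\ll\MM(\log X)^{-\delta}.
\]
\end{thm}

Let $\omega_R(d)$ count the primes up to $R$ that divide $d$. Put $K_0=(1-2\vartheta)\LL$ if $r=0$, and $K_0=0$ if $r=1$. Let $\G$ be the set of square-free $d$ with $K_0\le\omega_R(d)\le K$ that have between $1$ and $K$ prime factors in $(R,z]$. By Lemma \ref{afe}, the sum in Theorem \ref{tech} is $S_1+S_2+O(X^{1-\delta})$, where
\begin{align*}
S_1&:=\sum_{d\in\D\setminus\G}h(d)\big(L_d-M(d)\big)\Phi(\tfrac dX),\\
S_2&:=\sum_{d\in\D\cap\G}h(d)\Phi(\tfrac dX)\sums_{n>Y}T_n(d).
\end{align*}

We now factor $h1_\G$. Define the following functions, each equal to zero off the stated support.
\begin{itemize}
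\item $\theta_k(m)=2^{-k}h(m)$ on products of $k$ distinct primes up to $R$.
\item $u_j(v)=\prod_{p^e\|v}(1-e)(-h(p)/2)^e$ on products of $j$ primes up to $R$, repetition allowed. It vanishes unless $v$ is square-full.
\item $h'=h$ on products of between $1$ and $K$ primes in $(R,z]$.
\item $h''=h$ on integers with no prime factor up to $z$.
\end{itemize}

\begin{lem}\label{fac}
With $*$ denoting Dirichlet convolution,
\[
h1_\G=\sum_{K_0\le k_1+k_2+j\le K}\alpha*\beta,\qquad\alpha:=\theta_{k_1}*h'',\quad\beta:=\theta_{k_2}*h'*u_j.
\]
Each $\alpha$ is bounded by $1$ and supported on odd square-free integers. Each $\beta$ is supported on odd integers in $(R,z^{2K}]$, and $z^{2K}=X^{o(1)}$. For $A\ge R$ and $B\le X$,
\begin{align}
\sum_{a\sim A}|\alpha(a)|^2&\ll2^{-k_1}A(\log R)^{-1/2},\label{normA}\\
\sum_{\substack{b_1,b_2\sim B\\b_1b_2=\square}}|\beta(b_1)\beta(b_2)|&\ll2^{-k_2-j}B\LL(\log R)^{-1/2}.\label{normB}
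\end{align}
\end{lem}

\begin{proof}
At each $p\le R$ apply the identity
\[
1+2t=(1+t)^2\sum_{e\ge0}(1-e)(-t)^e,\qquad t=\tfrac12h(p)p^{-s},
\]
and collect terms by their number of prime factors. This gives the decomposition.

Put $\beta'=\theta_{k_2}*h'$. We have $|\alpha(a)|^2\le2^{-k_1-\omega_R(a)}$ and $|\beta'(m)|^2\le2^{-k_2-\omega_R(m)}$, and $\beta'$ is supported on square-free $m>R$. So \eqref{mean} gives \eqref{normA}, and also
\begin{equation}\label{block}
\sum_{m\sim M}|\beta'(m)|^2\ll2^{-k_2}M(\log R)^{-1/2}\qquad(M\ge1).
\end{equation}

Next, $|u_j|\le2^{-j/2}u^+$, where $u^+$ is multiplicative with $u^+(p^e)=(e-1)2^{-e/2}$ for $e\ge1$. Write the argument of $u_j$ as $c^2v$, with $c$ square-free, $v$ cube-full and $(c,v)=1$. The left side of \eqref{normB} is the squared $\ell^2$-norm of $n\mapsto\sum_{b\sim B,\,b^\flat=n}|\beta(b)|$. For fixed $v$, the map $m\mapsto(mv)^\flat$ is injective on square-free integers. By the triangle inequality the norm is at most
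\[
2^{-j/2}\sum_vu^+(v)\bigg(\sum_{m\le2B/v}|\beta'(m)|^2\Big(\sums_{c^2\le2B/(mv)}2^{-\omega(c)}\Big)^2\bigg)^{1/2}.
\]
By \eqref{mean}, the square of the sum over $c$ is $\ll\frac B{mv}/\log\frac{4B}{mv}$. Sum over dyadic ranges of $m$ using \eqref{block}; the logarithm produces a factor $O(\LL)$. Since $\sum u^+(v)v^{-1/2}$ converges over cube-full $v$, we obtain \eqref{normB}.
\end{proof}

\section{Upper bound for $S_1$}

\begin{lem}\label{S1}
We have $S_1\ll\MM(\log X)^{-\delta}$.
\end{lem}

\begin{proof}
Take absolute values, and replace $|\Phi|$ by a smooth majorant, again called $\Phi$. In Lemma \ref{nu} let $\mathcal P$ consist of all primes up to $z$. Let $g_1(p)=H(p)$ and $g_2(p)=1-\vartheta$ for $p\le R$, and let $g_1(p)=0$ and $g_2(p)=1$ for $p>R$. For square-free $d$,
\[
H(d)1_{d\notin\G}\le\nu(d):=\binom{\omega_z(d)}{K+1}+\nu_{g_1}(d)+1_{r=0}\,(1-\vartheta)^{-K_0}\nu_{g_2}(d).
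\]
The function $\nu$ is a non-negative divisor sum of level $X^{o(1)}$. Put $\Delta_0=\MM X^{-1}(\log X)^{-r}$, so that $\Delta_0\gg(\log X)^{-3/4}$. The mean values of the three terms of $\nu$ are bounded by
\[
(\log X)^{-60},\qquad\Delta_0(\log X)^{-\vartheta/4+o(1)},\qquad(\log X)^{-\vartheta(1-\vartheta)-(1-2\vartheta)\log(1-\vartheta)+o(1)}.
\]
The last exponent is negative. Hence $\sum_{d\ll X}\nu(d)\ll X\Delta_0(\log X)^{-\delta}$.

By Lemma \ref{typeI}, we may replace $L_d$ by $\sum^*_{n\mid Q}M_n(d)\ll(\log X)^r\LL^{O(1)}$ in $\sum_{d\in\D}\nu(d)L_d\Phi(d/X)$, with an error $O(X^{1-\delta})$. Since $L_d\ge0$, this bounds the contribution of $L_d$ to $S_1$.

For $M(d)$, put $P_s(d)=\sum^*_{n\le Y}\lambda_s(n)n^{-1/2-s}\leg nd$ with $|s|=1/\log X$. For a fixed integer $m\ge1$, the P\'olya--Vinogradov inequality gives
\[
\sum_{d\ll X,\ 2\nmid d}|P_s(d)|^{2m}\ll X\sums_{\substack{n_1,\dots,n_{2m}\le Y\\n_1\cdots n_{2m}=\square}}\prod_i\frac{\tau(n_i)}{\sqrt{n_i}}+Y^{O(m)}\ll X\LL^{O_m(1)}.
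\]
Since $H\le1$, H\"older's inequality bounds the contribution of $M(d)$ by
\[
X(\log X)^r\LL^{O_m(1)}\big(\Delta_0(\log X)^{-\delta}\big)^{1-1/(2m)}.
\]
This is acceptable when $m$ is large.
\end{proof}

\section{Sieving a mean square}

Put $D=y^{2K}$ and $W(x)=e^{-\pi x^2}$. In this section $A\ge1$ and $AD^4\le N\le X^2$. We let $\alpha$ be any sequence bounded by $1$ and supported on odd square-free $a\sim A$ in one class modulo $4$. Put $J=A^2D^4/N$, so that $J\le A$, and define
\[
\mathcal A(n):=\sum_a\alpha(a)\leg na,\qquad
\Sigma(\ell):=\sum_{\substack{n\ge1,\ \ell\mid n\\n^\flat>J}}W\Big(\frac nN\Big)|\mathcal A(n)|^2.
\]
We do not evaluate $\Sigma(\ell)$, since its off-diagonal terms need not be small. We show instead that they scale with $\ell$ as the diagonal does.

\begin{lem}\label{key}
We have $\Sigma(1)\ll N\sum_a|\alpha(a)|^2$. If $\ell$ runs over square-free integers up to $D$ with no prime factor up to $w$, then
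\[
\sum_\ell3^{\omega(\ell)}\Big|\Sigma(\ell)-\frac{\Sigma(1)}\ell\Big|\ll NAw^{-1/3}.
\]
\end{lem}

\begin{proof}
Write $n=n^\flat c^2$ and apply Lemma \ref{ls} for each $c$ and each dyadic range of $n^\flat>J$. This gives $\Sigma(1)\ll(N+A\sqrt{N/J})\sum|\alpha(a)|^2$. Since $A\sqrt{N/J}=N/D^2$, the first assertion follows.

For the second, we write $\lesssim$ for an inequality up to a factor $(\log X)^{O(1)}$. As $D\ge w$, an error $\lesssim NA/D^2$ in each $\Sigma(\ell)$ is acceptable. Expand the square, and let $T(a,a')$ be the coefficient of $\alpha(a)\overline{\alpha(a')}$ in $\Sigma(\ell)$. It vanishes unless $(\ell,aa')=1$.

\emph{The diagonal.} We have
\[
T(a,a)=1_{(\ell,a)=1}\frac N{2\ell}\frac{\phi(a)}a+O\big(\tau(a)+\sqrt{NJ}\big).
\]
The errors total $\lesssim A^2D^2\le NA/D^2$. Only $\lesssim A/w$ values of $a$ have $(\ell,a)>1$. So the diagonal is acceptable.

\emph{Poisson summation.} Let $a\ne a'$. Write $g=(a,a')$, $a=ga_1$, $a'=ga_2$ and $q=a_1a_2$. The condition $a\ne a'$ is equivalent to $g<A$. The character $\chi=\leg\cdot q$ is even and primitive, and $\leg n{aa'}=\chi(n)1_{(n,g)=1}$. Suppose $(\ell,aa')=1$. With $u=\ell e$, we have
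\[
T(a,a')=\sum_{e\mid g}\mu(e)\chi(u)\sum_{(un)^\flat>J}\chi(n)W\Big(\frac{un}N\Big).
\]
Without the condition $(un)^\flat>J$, the inner sum equals
\begin{equation}\label{dual}
\frac N{u\sqrt q}\sum_{k\ge1}\chi(k)W\Big(\frac{kN}{qu}\Big).
\end{equation}
If $(uk)^\flat>J$, then $kN/(qu)>JN/(qu^2)\ge D^2/4$, because $qu^2\le4A^2\ell^2$. These terms are negligible.

Both the remaining $k$ and the excluded $n$ are the integers $j'b^2$, where $j\le J$ is square-free, $j'=(uj)^\flat=uj/(u,j)^2$ and $b\ge1$. Put $G(s)=\frac12\pi^{-s/2}\Gamma(\frac s2)$ and $\Pi_q(s)=\prod_{p\mid q}(1-p^{-s})$. Mellin inversion gives
\[
\sum_{(b,q)=1}W(b^2/x)=\tfrac12G(\tfrac12)\Pi_q(1)\sqrt x+\Psi_q(x),
\]
where
\begin{equation}\label{Psi}
\Psi_q(x):=\frac1{2\pi i}\int_{(\sigma)}G(s)\zeta(2s)\Pi_q(2s)x^s\,ds,\qquad0<\sigma<\tfrac12.
\end{equation}
Use this with $x=qu/(Nj')$ in \eqref{dual}, and with $x=N/(uj')$ for the excluded $n$. The two main terms are equal and cancel. Since $\chi(uj')=\chi(j)$, we obtain, up to a negligible error,
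\begin{equation}\label{T}
\begin{split}
T(a,a')=1_{(\ell,aa')=1}\sums_{j\le J}\leg jq\sum_{e\mid g}\mu(e)\bigg\{&\frac N{u\sqrt q}\Psi_q\Big(\frac{q(u,j)^2}{Nj}\Big)\\
&-\Psi_q\Big(\frac{N(u,j)^2}{ju^2}\Big)\bigg\}.
\end{split}
\end{equation}

\emph{A bound for the dual sums.} Let $x,x'$ be sequences supported on odd square-free $a\sim A$. For $\Re s>0$ put
\[
E_g(j):=\sum_{(a_1,a_2)=1}x(ga_1)x'(ga_2)\leg j{a_1a_2}\Pi_{a_1a_2}(2s),
\]
and let $\|x\|_m^2:=\sum_{m\mid a}\tau(a)^2|x(a)|^2$. Remove the coprimality by M\"obius inversion, and apply the Cauchy--Schwarz inequality and Lemma \ref{ls}. This gives
\begin{equation}\label{E}
\sums_{j\le J_1}|E_g(j)|\lesssim\Big(J_1+\frac Ag\Big)\sum_{m\equiv0\,(g)}\tau(m)^2\|x\|_m\|x'\|_m
\end{equation}
for $J_1\le J$. If $x,x'$ are bounded, the sum over $m$ is $\lesssim\tau(g)^4A/g$.

We insert \eqref{Psi} into \eqref{T}, with $\sigma$ equal to $1/\log X$ or $\frac12-1/\log X$. On both lines $\int|G(s)\zeta(2s)|\,|ds|\lesssim1$. Since $q=aa'/g^2$, the powers of $q$ separate in $a$ and $a'$.

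For the second term in braces take $\sigma=1/\log X$. By \eqref{E}, it contributes $\lesssim JA+A^2\ll NA/D^4$ to $\Sigma(\ell)$.

For the first term, when $j>J/g^2$, take $\sigma=\frac12-1/\log X$. The factor multiplying $E_g(j)$ is then $\ll\tau(g)\sqrt{N/j}$. Split $j$ dyadically and use \eqref{E}. The contribution is
\[
\lesssim\sum_{g<A}\tau(g)^5\Big(\sqrt{NJ}+A\sqrt{N/J}\Big)\frac Ag\lesssim A^2D^2+\frac{NA}{D^2},
\]
which is acceptable.

\emph{The remaining terms.} These are the first term in braces with $j\le J/g^2$. Take $\sigma=1/\log X$. The dependence on $\ell$ is then only through the factor
\begin{equation}\label{factor}
\ell^{-1}\,1_{(\ell,a)=1}\,1_{(\ell,a')=1}\,(\ell,j)^{2s}.
\end{equation}
The other factors multiplying $E_g(j)$ are $\ll\tau(g)Ng/A$. Since $J/g^2\le A/g$, \eqref{E} gives
\begin{equation}\label{F}
\begin{split}
&\sum_{g<A}\tau(g)\frac{Ng}A\sums_{j\le J/g^2}|E_g(j)|\\
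&\qquad\lesssim N\Big(\sum_a\tau(a)^7|x(a)|^2\Big)^{1/2}\Big(\sum_a\tau(a)^7|x'(a)|^2\Big)^{1/2}.
\end{split}
\end{equation}
If $x$ or $x'$ is supported on integers sharing a prime with $\ell$, the right side is $\lesssim NAw^{-1/2}$. So deleting the two indicators in \eqref{factor} costs $\lesssim NAw^{-1/2}/\ell$, which is acceptable.

After this deletion, $x$ and $x'$ do not depend on $\ell$. For every $j\le J$,
\[
\sum_\ell\frac{3^{\omega(\ell)}}\ell\,|(\ell,j)^{2s}-1|\lesssim\sum_{p\mid j,\ p>w}\frac1p\lesssim\frac1w.
\]
By \eqref{F}, deleting $(\ell,j)^{2s}$ costs $\lesssim NA/w$ after summation over $\ell$. What is left is exactly $1/\ell$ times the corresponding part of $\Sigma(1)$.
\end{proof}

\section{Upper bound for $S_2$}

\begin{lem}\label{S2}
We have $S_2\ll X(\log X)^{-\delta}$ if $r=0$, and $S_2\ll X\LL^{O(1)}$ if $r=1$.
\end{lem}

\begin{proof}
Detect the class of $d$ modulo $Q$ by Dirichlet characters, and absorb them into $h$. Insert the definition of $T_n(d)$, and write
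\[
\Phi(t)V(x/t)=\int_{\mathbb R}F_x(\xi)t^{i\xi}\,d\xi,\qquad F_x(\xi)\ll\frac{\log^r(2+1/x)}{(1+|\xi|)^2(1+x)^{10}},
\]
with $t=d/X$ and $x=nc^2/X$. The factor $d^{i\xi}1_{(d,c)=1}$ can also be absorbed into $h$. By the last assertion of Lemma \ref{afe}, the sum over $c$ produces a factor
\[
\mathfrak w(N):=\log^4(2+X/N)\,(1+N/X)^{-10}.
\]

Let $S(\mathcal N)$ be the contribution to $S_2$ of a set $\mathcal N$ of square-free $n\sim N$. Lemma \ref{ls} gives directly
\begin{equation}\label{bA}
S(\mathcal N)\ll\mathfrak w(N)\sqrt{X(X+N)}\Big(\frac1N\sum_{n\in\mathcal N}\lambda(n)^2\Big)^{1/2}.
\end{equation}
Alternatively, we may first use Lemma \ref{fac} to write $d=ab$, with $a\sim A$, $b\sim B$ and $AB\asymp X$. There are $O(\LL^3\log X)$ choices of $k_1,k_2,j,A,B$, and $R\ll B\le X^{o(1)}$. Hence
\begin{equation}\label{bB}
S(\mathcal N)\ll\frac{\mathfrak w(N)\LL^3\log X}{\sqrt N}\,\sup\sum_{n\in\mathcal N}|\lambda(n)\mathcal A(n)\mathcal B(n)|.
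\end{equation}
Here $\mathcal A(n)=\sum_{a\sim A}\alpha(a)\leg na$ and $\mathcal B(n)=\sum_{b\sim B}\beta(b)\leg nb$. The supremum is over these choices and over all multiplicative $h$ bounded by $1$.

By \eqref{bA} and the Rankin--Selberg bound, the terms $N>X\log X$ contribute $O(X/\log X)$. So do the remaining $n$ with $\omega(n)>K$, since for them
\[
\sum\lambda(n)^2\le2^{-K}\sums_{n\sim N}8^{\omega(n)}\ll N(\log X)^{-60}.
\]
From now on $\omega(n)\le K$, so $|\lambda(n)|\le(\log X)^{70}$.

\emph{The range $Y\ll N\le X/Y$.} Apply Lemma \ref{ls} to $\mathcal A$. Apply it also to $\mathcal B$ with the argument $v$ of $u_j$ fixed, noting that $\sum_v|u_j(v)|v^{-1/2}\ll\log X$. This gives
\[
\sums_{n\sim N}|\mathcal A(n)\mathcal B(n)|\ll\sqrt{(N+A)(N+B)AB}\,\log X.
\]
By \eqref{bB}, each such $N$ contributes
\[
\ll X(\log X)^{77}\Big(\frac NX+\frac1A+\frac1B+\frac1N\Big)^{1/2}\ll X(\log X)^{-23}.
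\]

\emph{The range $X/Y<N\le X\log X$.} There are $O(\LL)$ values of $N$, and $\mathfrak w(N)\ll\LL^4$. Thus \eqref{bA} completes the proof when $r=1$.

Let $r=0$. Write $n'$ for the product of the primes outside $(w,y]$ that divide $n$. Since $\lambda(p)^4-\lambda(p)^2\le12$, \eqref{mean} gives
\[
\sums_{n\sim N}\lambda(n)^2\lambda(n')^2\ll N(\log X)^{24\vartheta+o(1)}.
\]
Combine this and Lemma \ref{st} with \eqref{bA}. The $n$ with $\lambda(n')^2>(\log X)^{25\vartheta}$ or $|\lambda(n)|\le(\log X)^{1/5}$ then contribute $O(X(\log X)^{-\delta})$.

Let $\nu$ be the function of Lemma \ref{nu} for $g(p)=\lambda(p)^2$ on the primes in $(w,y]$. It has level $D$, and $\sum\xi_\ell/\ell\ll(\log X)^{o(1)}$. Every remaining $n$ satisfies
\begin{equation}\label{gain}
|\lambda(n)|\le(\log X)^{-1/5}\lambda(n)^2\le(\log X)^{25\vartheta-1/5}\nu(n).
\end{equation}

We have $N/A\gg R/Y$, which is much larger than $D^4$. So Lemma \ref{key} applies after splitting $a$ into classes modulo $4$. Every square-free $n\sim N$ has $n^\flat>J$, and $\nu\ge0$. Hence, for each class,
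\[
\sums_{n\sim N}\nu(n)|\mathcal A(n)|^2\ll\sum_\ell\xi_\ell\Sigma(\ell)=\Sigma(1)\sum_\ell\frac{\xi_\ell}\ell+O(NAw^{-1/3}).
\]
By \eqref{normA} and $k_1\le K$, it follows that
\begin{equation}\label{mA}
\sums_{n\sim N}\nu(n)|\mathcal A(n)|^2\ll2^{-k_1}NA(\log R)^{-1/2}(\log X)^{o(1)}.
\end{equation}

For $\mathcal B$, extend the sum to all $n\le2N$ and expand the square. If $b_1b_2$ is not a square, then $\sum_{n\le2N}\nu(n)\leg n{b_1b_2}\ll X^{o(1)}$. Otherwise this sum is $\ll N(\log X)^{o(1)}$. So \eqref{normB} gives
\begin{equation}\label{mB}
\sums_{n\sim N}\nu(n)|\mathcal B(n)|^2\ll2^{-k_2-j}NB(\log R)^{-1/2}(\log X)^{o(1)}.
\end{equation}

Insert \eqref{gain} into \eqref{bB}, and apply the Cauchy--Schwarz inequality with \eqref{mA} and \eqref{mB}. Since $k_1+k_2+j\ge(1-2\vartheta)\LL$, the remaining $n$ contribute $\ll X(\log X)^{e_0+o(1)}$, where
\[
e_0=1+25\vartheta-\frac15-\frac{(1-2\vartheta)\log2}2-\frac{1-\vartheta}2<-\frac1{50}.\qedhere
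\]
\end{proof}

When $r=1$ we have $\MM\gg X(\log X)^{1/4}$. Lemmas \ref{S1} and \ref{S2} therefore prove Theorem \ref{tech}.

\section{Proof of Theorems \ref{main} and \ref{reg}}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{tech} gives the formula with $Y$ in place of $U$. We shorten the sum over $n$ by the method of \cite{MV}. Let $F=h\eta_0\psi$, with $\psi$ a character modulo $Q$. Let $P(d)=\sum^*_{n\sim N}y_n\leg nd$, with $N\le Y$ and $|y_n|\le\tau(n)/\sqrt n$. It suffices to prove
\begin{equation}\label{short}
\sum_dF(d)P(d)\Phi(\tfrac dX)\ll XN^{-1/3}+X\LL^{O(1)}/\log X.
\end{equation}

For $T\ge Y^{10}$, the large sieve of Bombieri--Davenport \cite{BD} gives
\begin{equation}\label{BD}
\sums_{n\sim N}\Big|\sum_{p\sim T}b_p\leg np\Big|^2\ll\frac T{\log T}\sum_{p\sim T}|b_p|^2.
\end{equation}
Insert $1=\sum_{p\mid d}\log p/\log d$ into \eqref{short}. Write $d=mp$ with $m\sim M$, $p\sim T$ and $MT\asymp X$.

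There are $O(\LL)$ ranges with $\min(M,T)<Y^{10}$. Each contributes $\ll X\LL^{O(1)}/\log X$, by Lemma \ref{ls} in the variable $m$ if $T$ is small, and by the dual of \eqref{BD} if $M$ is small.

In the other ranges, replacing $F(mp)$ by $F(m)F(p)$ costs $O(X/Y)$ in total. Separate $m$ and $p$ by Mellin inversion. We have $\sum_{m\sim M}|F(m)|^2\ll M$ and $y_n\ll N^{-1/3}$. So Lemma \ref{ls} and \eqref{BD} bound each range by
\[
\frac M{\log X}\sup_{\xi\in\mathbb R}\Big(\sums_{n\sim N}|y_n|^2\Big|\sum_{p\sim T}F(p)p^{i\xi}\log p\leg np\Big|^2\Big)^{1/2}\ll\frac{XN^{-1/3}}{\log X}.
\]
Summing over the $O(\log X)$ ranges proves \eqref{short}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Let $f$ be attached to $E$. The fundamental discriminants coprime to $Q$ with root number $-1$ are the integers $\Delta=\pm d\equiv1\pmod4$, where $d$ runs over finitely many sets $\D$ with $r=1$. There is at least one such set. Fix one.

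For $p\nmid Q$ put $h(p)=H(p)=1/\#E(\mathbb F_p)[2]$. By Chebotarev's theorem its mean is $a(E)$. The Tamagawa number of $E_\Delta$ at $p\mid d$ is $1/h(p)$; see \cite[Section 5]{RS}. The Tamagawa numbers at $p\mid Q$, and $\sqrt d$ times the real period, are constant on $\D$. The torsion subgroup has order $\#E(\mathbb Q)[2]$ for all but finitely many $d$. Apart from those $d$, therefore,
\[
S(E_\Delta)\operatorname{Reg}(E_\Delta)=c_1\sqrt d\,h(d)L_d\qquad(\Delta\in\mathcal E_1),
\]
with $c_1>0$ depending on $\D$. If $\Delta\notin\mathcal E_1$, then $L_d=0$. By positivity and partial summation, it is enough to show that, for some $c_2>0$,
\begin{equation}\label{goal}
\sum_{d\in\D}h(d)L_d\Phi(\tfrac dX)=\Big(c_2\int\Phi+o(1)\Big)X(\log X)^{a(E)}.
\end{equation}
Here $\MM\asymp X(\log X)^{a(E)}$, so Theorem \ref{tech} lets us replace $L_d$ by $M(d)$.

Consider $n\le Y$ with $n\nmid Q$. Put $F(d)=h(d)\eta_s(d)\psi(d)\leg nd$, where $\psi$ is a character modulo $Q$ and $|s|=1/\log X$. The function $h(p)$ is a linear combination of the irreducible characters of $\operatorname{Gal}(\mathbb Q(E[2])/\mathbb Q)$ at the Frobenius of $p$. Each of these is abelian or induced from a quadratic field, and is unramified outside $Q$. The character $\psi\leg n\cdot$ ramifies at a prime not dividing $Q$. The Siegel--Walfisz theorem for Dirichlet and Hecke characters therefore gives
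\[
\sum_{p\le x}F(p)\ll_Cx(\log X)^{-C}\qquad\big(\exp(\sqrt{\log X})\le x\ll X\big).
\]
Integers with no prime factor above $\exp(\sqrt{\log X})$ are negligible. For the others, sum first over the largest prime factor. This gives $\sum_{d\le x}F(d)\ll_CX(\log X)^{-C}$ for $x\ll X$. So these $n$ contribute $O(X)$.

For $n\mid Q$ the symbol $\leg nd$ is constant on $\D$, and
\[
\sums_{n\mid Q}M_n(d)=2Z(0)\prod_{p\mid Q}\Big(1+\frac{\lambda_0(p)\chi_d(p)}{\sqrt p}\Big)\eta_0(d)\big(\log X+O(\LL)\big).
\]
The product is positive, since $|\lambda_0(p)|<\sqrt p$. Finally, apply the Selberg--Delange method to $h\eta_0\psi$. For the principal character, its partial sums are asymptotic to a positive multiple of $x(\log x)^{a(E)-1}$. For any other $\psi$, the mean of $h(p)\psi(p)$ has real part less than $a(E)$, because $h(p)>0$. Those partial sums are of lower order. This proves \eqref{goal}.
\end{proof}

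\end{document}
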